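\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp volume comparison and volume doubling]{Sharp volume comparison and volume doubling for locally finite weighted graphs with $CD(n,-K)$ condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Bishop-Gromov theorem for weighted graphs satisfying the classical condition $CD(n,-K)$ with $n\geq2$ and $K\geq0$. Balls are taken in the distance induced by the carr\'e du champ, and their volume ratios are compared with those of the $n$-dimensional model space. The error depends only on $n$ and on the length of the edges relative to the radius and to the curvature scale. It does not involve the vertex degrees or the vertex measure. Explicit birth and death chains show that the comparison is sharp. For the graph distance we deduce
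\begin{equation*}
V(x,R)\leq C(R/r)^n e^{c\sqrt K R}V(x,r)
\end{equation*}
on every uniformly elliptic graph. We also obtain an analogue of Cheng's bound for the bottom of the spectrum.
\end{abstract}

\maketitle

\section{Introduction}
For $n\geq2$ and $K\geq0$, set
\begin{equation*}
\kappa=\frac{K}{n-1},\qquad S(s)=\frac{\sinh(\sqrt\kappa s)}{\sqrt\kappa},\qquad v(r)=\int_0^rS(s)^{n-1}ds,
\end{equation*}
with $S(s)=s$ when $K=0$. On a complete Riemannian $n$-manifold with $\operatorname{Ric}\geq-K$, the Bishop-Gromov theorem states that $V(x,R)/V(x,r)\leq v(R)/v(r)$ for $r\leq R$. In particular,
\begin{equation}\label{doubling}
V(x,2r)\leq Ce^{c\sqrt Kr}V(x,r)
\end{equation}
holds with $C=2^n$ and $c=\sqrt{n-1}$.

On graphs, volume estimates under Bakry-\'Emery type conditions \cite{BE} were first obtained from nonlinear versions of the curvature dimension inequality. In 2015, Bauer et al. \cite{Bauer} derived polynomial growth from $CDE(n,0)$, and in 2019 Horn et al. \cite{Horn} derived volume doubling from $CDE'(n,0)$. M\"unch \cite{MunchCD} reached the classical condition $CD(n,0)$ on finite graphs by means of a modified heat equation, and Pajot-Russ \cite{PR} extended his theorem to infinite uniformly elliptic graphs. For unweighted graphs of bounded degree satisfying $CD(\infty,0)$, doubling was proved in 2026 by Blachar-Pajot-Salez \cite{BPS} in the edge-regular case and by Guo-Huang-Huang \cite{GHH} in general.

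Negative curvature bounds were treated by Zhang \cite{Zhang}, whose work is our starting point. Zhang proved \eqref{doubling} under the condition $CD\psi(n,-K)$ of \cite{MunchPsi}. The constants depend on $n$, $\psi$, the maximal weighted degree $D_\mu$, the maximal vertex measure $\mu_{\max}$ and the minimal edge weight $w_{\min}$. Ding-Liu-Zhou \cite{DLZ} then obtained \eqref{doubling} under $CD(\infty,-K)$, assuming that both the jump rates and the vertex measure are bounded above and below. For $K=0$ they also proved $V(x,R)\leq CR^{\lfloor d/2\rfloor}$, where $d$ is the maximal degree. In all these doubling theorems the constants depend on bounds for the local geometry, and no comparison with the model volume $v$ is obtained. Comparison theorems with a model space were proved by Hua-Münch \cite{HM} for birth and death chains.

In this paper, we show that \eqref{doubling} holds on graphs with the Riemannian constants, up to an error that vanishes with the mesh size. We use the distance
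\begin{equation}\label{rho}
\rho(x,y):=\sup\{f(y)-f(x):\Gamma f\leq1\text{ on }V\},\qquad h:=\sup_{x\sim y}\rho(x,y).
\end{equation}
On a manifold this formula gives the Riemannian distance. On graphs it goes back to Davies \cite{Davies}, and Liu-M\"unch-Peyerimhoff \cite{LMP} used it for diameter bounds. We write $V_\rho(x,r)$ and $V(x,r)$ for the volumes of open balls for $\rho$ and for the graph distance. Our graphs satisfy $D_\mu<\infty$, but the value of $D_\mu$ plays no role in the first result.

\begin{theorem}\label{main}
For $n\geq2$ and $\varepsilon>0$ there is $\delta=\delta(n,\varepsilon)>0$ with the following property. Let $G$ be a locally finite weighted graph satisfying the $CD(n,-K)$ condition with $K\geq0$, $h<\infty$ and $h\sqrt K\leq\delta$. Then for any $x\in V$ and $h/\delta\leq r\leq R$,
\begin{equation}\label{BG}
\frac{V_\rho(x,R)}{V_\rho(x,r)}\leq(1+\varepsilon)e^{\varepsilon\sqrt KR}\,\frac{v(R)}{v(r)}.
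\end{equation}
When $K=0$, there is $C=C(n)$ such that for $Ch\leq r\leq R$,
\begin{equation}\label{BG0}
\frac{V_\rho(x,R)}{V_\rho(x,r)}\leq\left(1+C\left(\frac hr\right)^{1/18}\right)\left(\frac Rr\right)^n.
\end{equation}
\end{theorem}

In the stated range, $V_\rho$ therefore satisfies \eqref{doubling} with $C=(1+\varepsilon)2^n$ and $c=\sqrt{n-1}+2\varepsilon$. Neither $2^n$ nor $\sqrt{n-1}$ can be lowered: for all $n\geq2$, $K\geq0$ and $r\leq R$, Example \ref{sharp} gives finite graphs with $h\to0$ whose volume ratios tend to $v(R)/v(r)$. For unit weights and the counting measure one has $h\leq\sqrt2$, so \eqref{BG0} is uniform over all such graphs satisfying $CD(n,0)$, however large their degrees are.

Our second result concerns the graph distance and has no restriction on the radii or on $K$.

\begin{theorem}\label{graph}
Let $G$ be a locally finite weighted graph satisfying the $CD(n,-K)$ condition with $n\geq2$ and $K\geq0$. Assume that $w_{xy}/\mu(x)\geq q_0>0$ whenever $x\sim y$. Then there are $c,C$ depending only on $n$ and $D_\mu/q_0$ such that for any $x\in V$ and $0<r\leq R$,
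\begin{equation*}
V(x,R)\leq C\left(\frac Rr\right)^ne^{c\sqrt{K/q_0}\,R}\,V(x,r).
\end{equation*}
\end{theorem}

For every $\psi$ allowed in the doubling theorem of \cite{Zhang}, Lemma \ref{psi} shows that $CD\psi(n,-K)$ implies $CD(N,-K)$ with $N=N(n,\psi)$. That theorem is thus the case $R=2r$, $q_0=w_{\min}/\mu_{\max}$ of Theorem \ref{graph}. The case $K=0$ gives the doubling theorems of \cite{MunchCD,PR} with the exponent $n$. Compared with \cite{DLZ}, we remove both bounds on the measure and, in Theorem \ref{main}, find the optimal constants. We do require $n<\infty$, so our results do not contain the dimension free statements of \cite{DLZ,GHH}. In the present generality this requirement is necessary; see Remark \ref{necessary}.

The main step is a Laplacian comparison inequality for $\rho$. We obtain it from a viscous Hamilton-Jacobi equation, which is the modified heat equation of \cite{MunchCD} with a small viscosity and an added reaction term. The unknown approximates $(\cosh\sqrt\kappa\rho-1)/\kappa$. The eikonal equation for this function is quadratic, so the Bochner computation needs only the product rule, which is exact on graphs. A second difficulty is that $\Gamma(\rho(x,\cdot))$ need not be close to $1$ and $\rho$ need not be a path metric. We deal with both by a regularization lemma that is independent of the degrees.

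The paper is organized as follows. Section 2 contains the notation and the evolution equations. In Section 3, we prove a heat retention estimate and the regularization lemma. Section 4 establishes the Laplacian comparison. In Section 5, we prove the two theorems, discuss sharpness and give a spectral application.

\section{Preliminaries}
Throughout, $G=(V,E)$ is a connected locally finite graph with at least two vertices, a measure $\mu:V\to(0,\infty)$ and symmetric edge weights $w_{xy}>0$. Put $q_{xy}=w_{xy}/\mu(x)$ and $D_x=\sum_{y\sim x}q_{xy}$. Our only standing assumption is $D_\mu:=\sup_xD_x<\infty$. The graph distance is denoted by $d$.

\subsection{Curvature dimension conditions}
With $\nabla_{xy}f=f(y)-f(x)$, define
\begin{equation*}
\Delta f(x)=\sum_{y\sim x}q_{xy}\nabla_{xy}f,\qquad\Gamma(f,g)(x)=\frac12\sum_{y\sim x}q_{xy}\nabla_{xy}f\,\nabla_{xy}g,
\end{equation*}
$\Gamma f=\Gamma(f,f)$ and $2\Gamma_2f=\Delta\Gamma f-2\Gamma(f,\Delta f)$. The condition $CD(n,-K)$ means that
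\begin{equation*}
\Gamma_2f\geq\frac1n(\Delta f)^2-K\Gamma f\qquad\text{for all }f\in\mathbb R^V.
\end{equation*}

Let $B_\rho(x,r)=\{y:\rho(x,y)<r\}$. From \eqref{rho},
\begin{equation}\label{lip}
|f(y)-f(x)|\leq\|\Gamma f\|_\infty^{1/2}\rho(x,y),\qquad\sqrt{2/D_\mu}\,d\leq\rho\leq hd.
\end{equation}
In particular, balls are finite. If $q_{xy}\geq q_0$ on all edges, then $h\leq\sqrt{2/q_0}$. Multiplying all edge weights by $r^2$ replaces $(\rho,h,K)$ by $(\rho/r,h/r,Kr^2)$ and preserves $n$ and $\mu$. We refer to this as scaling.

For a concave $\psi\in C^1(0,\infty)$, let $\overline\psi(s)=\psi'(1)(s-1)-\psi(s)+\psi(1)$. For $f>0$ and $t_{xy}=f(y)/f(x)$, the operators of \cite{MunchPsi,Zhang}, written as sums over neighbors, are
\begin{gather*}
\Gamma^\psi f(x)=\sum_{y\sim x}q_{xy}\overline\psi(t_{xy}),\qquad\Delta^\psi f=\psi'(1)\frac{\Delta f}f-\Gamma^\psi f,\\
2\Gamma_2^\psi f(x)=\sum_{y\sim x}q_{xy}t_{xy}\left[\nabla_{xy}\Gamma^\psi f-\overline\psi'(t_{xy})\nabla_{xy}\frac{\Delta f}f\right].
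\end{gather*}
The condition $CD\psi(n,-K)$ is $\Gamma_2^\psi f\geq\frac1n(\Delta^\psi f)^2-K\Gamma^\psi f$ for all $f>0$. The doubling theorem of \cite{Zhang} assumes, in terms of $\Psi(s)=\overline\psi(e^s)$, that
\begin{equation}\label{psiass}
\psi'(1)>0,\qquad\inf_{s>0}\Psi(s)/s^2>0,\qquad\Psi(s)=O(s^2)\ \text{ as }s\to0.
\end{equation}
For smooth $\psi$ the next lemma is due to M\"unch \cite{MunchRem,MunchPsi}. An averaging argument removes the smoothness.

\begin{lemma}\label{psi}
If $\psi$ satisfies \eqref{psiass}, there is $a=a(\psi)>0$ such that $CD\psi(n,-K)$ implies $CD(an/\psi'(1)^2,-K)$.
\end{lemma}

\begin{proof}
By convexity, $0\leq t\overline\psi'(1+t)\leq\overline\psi(1+2t)$ for small $|t|$, so $\Psi'(s)=O(|s|)$. Fix $g\in\mathbb R^V$ and $x\in V$, and let $f=e^{\epsilon g}$. At $x$, as $\epsilon\to0$,
\begin{gather*}
\Gamma^\psi f=\sum_{y\sim x}q_{xy}\Psi(\epsilon\nabla_{xy}g),\qquad\Delta^\psi f=\epsilon\psi'(1)\Delta g+O(\epsilon^2),\\
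2\Gamma_2^\psi f=\Delta\Gamma^\psi f-\epsilon\sum_{y\sim x}q_{xy}\Psi'(\epsilon\nabla_{xy}g)\nabla_{xy}\Delta g+O(|\epsilon|^3).
\end{gather*}
Let $\langle\cdot\rangle_\tau$ be the mean over $\tau\leq|\epsilon|\leq1$ with respect to $d\epsilon/|\epsilon|$. By \eqref{psiass}, along some sequence $\tau\to0$ we have $\langle\Psi(\epsilon)/\epsilon^2\rangle_\tau\to a/2\in(0,\infty)$. A change of variables gives $\langle\Psi(\epsilon s)/\epsilon^2\rangle_\tau\to as^2/2$ for every $s\in\mathbb R$. Since $\Psi(\epsilon s)/\epsilon^2$ is bounded, the mean of
\begin{equation*}
\epsilon\frac d{d\epsilon}\frac{\Psi(\epsilon s)}{\epsilon^2}=\frac{s\Psi'(\epsilon s)}\epsilon-\frac{2\Psi(\epsilon s)}{\epsilon^2}
\end{equation*}
tends to zero. Hence $\langle\Psi'(\epsilon s)/\epsilon\rangle_\tau\to as$. Dividing the $CD\psi$ inequality by $\epsilon^2$ and averaging, we obtain $a\Gamma_2g\geq\frac{\psi'(1)^2}n(\Delta g)^2-aK\Gamma g$.
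\end{proof}

\subsection{Heat semigroup and a nonlinear flow}
The operator $\Delta$ is bounded on $\ell^\infty(V)$. The semigroup $P_t=e^{t\Delta}$ is Markov and symmetric with respect to $\mu$, so it preserves the integral of a nonnegative function. The following estimate is standard; compare \cite{BL}.

\begin{lemma}\label{linear}
Assume $CD(n,-K)$ with $K\geq0$. If $f\in\ell^\infty(V)$ and $\Gamma f\leq1$, then
\begin{equation*}
\Gamma P_tf+\frac{2t}n(\Delta P_tf)^2\leq e^{2Kt},\qquad|P_tf-f|\leq e^{Kt}\sqrt{2nt}.
\end{equation*}
\end{lemma}

\begin{proof}
By $CD(n,-K)$ and Jensen's inequality,
\begin{equation*}
\partial_s\left(e^{2Ks}P_s\Gamma P_{t-s}f\right)\geq\frac2nP_s\left((\Delta P_{t-s}f)^2\right)\geq\frac2n(\Delta P_tf)^2.
\end{equation*}
Integration over $[0,t]$ gives the first bound. The second follows by integrating $\partial_tP_tf=\Delta P_tf$.
\end{proof}

\begin{lemma}\label{max}
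Let $\mathcal L_tg(x)=\sum_{y\sim x}a_t(x,y)\nabla_{xy}g$ with $0\leq a_t(x,y)\leq Mq_{xy}$. Suppose that $g\in C^1([0,T];\ell^\infty(V))$, $g_0\leq0$, and $(\partial_t-\mathcal L_t)g\leq Mg$ wherever $g>0$. Then $g\leq0$.
\end{lemma}

\begin{proof}
Let $m(t)=\sup_V(g_t)_+$. Wherever $g>0$ we have $\partial_tg\leq M(D_\mu+1)m$. Thus $m(t)\leq M(D_\mu+1)\int_0^tm$, and Gronwall's inequality gives $m=0$.
\end{proof}

Let $\nu>0$ and let $F:\mathbb R\to\mathbb R$ have a locally Lipschitz derivative. Consider
\begin{equation}\label{flow}
\partial_tu=\nu\Delta u-\Gamma u+F(u).
\end{equation}
For $\nu=1$ and $F=0$, the function $-u$ solves the modified heat equation of \cite{MunchCD}. The right side of \eqref{flow} is a $C^1$ map on $\ell^\infty(V)$ which is Lipschitz on bounded sets. Each bounded initial value therefore has a unique solution, of class $C^2$ in time, which exists as long as it stays bounded. We write $u_t=u(t,\cdot)$ and
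\begin{equation*}
\mathcal Lg(x)=\nu\Delta g(x)-2\Gamma(u,g)(x)=\sum_{y\sim x}q_{xy}(\nu-\nabla_{xy}u)\nabla_{xy}g.
\end{equation*}
By \eqref{lip}, Lemma \ref{max} applies to $\mathcal L$ as long as
\begin{equation}\label{markov}
h\|\Gamma u_t\|_\infty^{1/2}\leq\nu.
\end{equation}
Differentiating \eqref{flow} and using $\Delta\Gamma u=2\Gamma_2u+2\Gamma(u,\Delta u)$, we find
\begin{equation}\label{ident}
\begin{aligned}
(\partial_t-\mathcal L)u&=\Gamma u+F(u),&(\partial_t-\mathcal L)\Gamma u&=-2\nu\Gamma_2u+2\Gamma(u,F(u)),\\
(\partial_t-\mathcal L)\partial_tu&=F'(u)\partial_tu,\quad&(\partial_t-\mathcal L)\Delta u&=-2\Gamma_2u+\Delta F(u).
\end{aligned}
\end{equation}

\section{Heat retention and regularization}
In Sections 3 and 4 we work at unit scale. We fix $n\geq2$ and $\Lambda\geq0$, and assume that
\begin{equation}\label{N}
G\text{ satisfies }CD(n,-K),\qquad0\leq K\leq\Lambda,\qquad h\leq h_0.
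\end{equation}
The positive constants $c,C,h_0$ depend only on $n$ and $\Lambda$, and $h_0$ is decreased finitely many times without further mention. We put $\theta=h^{1/3}$.

The first lemma combines the gradient bound and the comparison with the linear flow used in \cite{MunchCD} with an estimate of Hamilton type \cite{Hamilton}. It plays the role of the log-Harnack inequality in \cite{DLZ}.

\begin{lemma}\label{retention}
Assume \eqref{N}. There are $T>0$ and $c_0\in(0,1)$, depending only on $n$ and $\Lambda$, with the following property. If $0\leq g\in\ell^\infty(V)$, $\Gamma g\leq1$ and $g(x)\leq\frac18$, then
\begin{equation*}
P_T\mathbf 1_{\{g<1\}}\geq c_0\quad\text{on }B_\rho(x,20).
\end{equation*}
\end{lemma}

\begin{proof}
Choose $T\leq1/(256n)$ with $e^{2\Lambda T}\leq2$, and put $\lambda=4(4+1600/T)$. Solve \eqref{flow} with $\nu=1$, $F=0$ and $u_0=\lambda g$. As long as \eqref{markov} holds and $t\leq T$, \eqref{ident} gives
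\begin{equation*}
(\partial_t-\mathcal L)(e^{-2Kt}\Gamma u)\leq0,\qquad(\partial_t-\mathcal L)(te^{-2Kt}\Gamma u-u)\leq0.
\end{equation*}
By Lemma \ref{max}, $\Gamma u\leq2\lambda^2$ and $t\Gamma u\leq2u$. If $2\lambda h\leq1$, then \eqref{markov} remains strict and $|\partial_tu|\leq D_\mu+2\lambda^2$. Hence the solution and these bounds extend to $[0,T]$.

Since $|\sqrt a-\sqrt b|\leq|a-b|/\sqrt a$, we have $\Gamma\sqrt{1+u_T}\leq2/T$. Thus \eqref{lip} gives
\begin{equation}\label{ham}
1+u_T(y)\leq2(1+u_T(x))+1600/T,\qquad y\in B_\rho(x,20).
\end{equation}
Next, $|e^{-s}-1+s-s^2/2|\leq|s|^3/2$ for $|s|\leq1$, so
\begin{equation*}
|(\partial_t-\Delta)e^{-u}|\leq\sqrt2\lambda h\,\Gamma u\,e^{-u}\leq e^{-u}
\end{equation*}
for small $h$. Lemma \ref{max} yields $|u_T+\log P_Te^{-\lambda g}|\leq T\leq1$. By Jensen's inequality and Lemma \ref{linear}, $u_T(x)\leq1+\lambda P_Tg(x)\leq1+\lambda/4$. Now \eqref{ham} gives
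\begin{equation*}
-\log P_Te^{-\lambda g}(y)\leq4+\lambda/2+1600/T=3\lambda/4.
\end{equation*}
Since $e^{-\lambda g}\leq\mathbf 1_{\{g<1\}}+e^{-\lambda}$, we may take $c_0=e^{-3\lambda/4}-e^{-\lambda}$.
\end{proof}

Taking a maximum does not preserve a bound on $\Gamma$. For $f_1,\dots,f_N$ and $\ell>0$ we use instead
\begin{equation*}
\mathcal M_\ell(f_i)_i=\ell\log\sum_ie^{f_i/\ell},
\end{equation*}
which lies between $\max_if_i$ and $\max_if_i+\ell\log N$. If $\Gamma f_i\leq A^2$ for all $i$, then
\begin{equation}\label{soft}
\Gamma\bigl(\mathcal M_\ell(f_i)_i\bigr)\leq A^2e^{2Ah/\ell}.
\end{equation}
Indeed, the increment of this function along an edge $xy$ is $\int_0^1\sum_i\pi_i^s\nabla_{xy}f_i\,ds$, where $\pi^s$ is the probability vector proportional to $\exp((f_i(x)+s\nabla_{xy}f_i)/\ell)$. We have $\pi_i^s\leq e^{2Ah/\ell}\pi_i^0$, and $\pi^0$ does not depend on $y$. Jensen's inequality and summation over $y$ give \eqref{soft}.

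\begin{lemma}\label{packing}
Assume \eqref{N}. For $\sqrt h\leq\ell\leq1$, an $\ell$-separated subset of a $\rho$-ball of radius $4$ has at most $C\ell^{-C}$ points.
\end{lemma}

\begin{proof}
Let $N=\lfloor1/c_0\rfloor+1$, and suppose that $x_1,\dots,x_N\in B_\rho(o,20)$ have mutual distances at least $5$. For $j<k$ choose $f_{jk}$ with $\Gamma f_{jk}\leq1$ and $f_{jk}(x_k)-f_{jk}(x_j)\geq4$. Put
\begin{equation*}
g_i=\min\left\{1,\tfrac12\mathcal M_{2h}\bigl(|f_{jk}-f_{jk}(x_i)|\bigr)_{j<k}\right\}.
\end{equation*}
Then $g_i\geq0$, $\Gamma g_i\leq e/4$ and $g_i(x_i)\leq2h\log N\leq\frac18$. On $\{g_i<1\}$ we have $|f_{jk}-f_{jk}(x_i)|<2$ for all $j<k$, so these sets are disjoint. Lemma \ref{retention} gives $1\geq\sum_iP_T\mathbf 1_{\{g_i<1\}}(o)\geq Nc_0$, a contradiction.

Thus a ball of radius $20$ is covered by $N$ balls of radius $5$. By scaling, a ball of radius $s$ is covered by $N$ balls of radius $s/4$ whenever $Ch\leq s\leq20$. Iterate until the radius is below $\ell/2$.
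\end{proof}

\begin{theorem}\label{smooth}
Assume \eqref{N}. Let $g\in\mathbb R^V$ satisfy $|g(y)-g(z)|\leq\rho(y,z)$ whenever $\rho(y,z)\leq8$. Then there is $\tilde g\in\mathbb R^V$ with
\begin{equation*}
|\tilde g-g|\leq C\theta,\qquad\Gamma\tilde g\leq1+C\theta.
\end{equation*}
If $g$ is bounded, we may also require $|\Delta\tilde g|\leq C/\theta$.
\end{theorem}

\begin{proof}
We first approximate $g$ on a ball $B_\rho(o,4)$. Let $\ell=\sqrt h$ and let $Y$ be a maximal $\ell$-separated subset of this ball. For $z,z'\in Y$ choose $f_{zz'}$ with $\Gamma f_{zz'}\leq1$, $f_{zz'}(z)=0$ and $f_{zz'}(z')\geq\rho(z,z')-\ell$. For $y\in B_\rho(o,4)$,
\begin{equation*}
\rho(z,y)-3\ell\leq\max_{z'\in Y}f_{zz'}(y)\leq\rho(z,y),\qquad0\leq\min_{z\in Y}\bigl(g(z)+\rho(z,y)\bigr)-g(y)\leq2\ell.
\end{equation*}
Define $g_o=-\mathcal M_\ell\bigl(-g(z)-\mathcal M_\ell(f_{zz'})_{z'}\bigr)_z$. Lemma \ref{packing} gives $\ell\log|Y|\leq C\theta$. Using \eqref{soft} twice, we get
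\begin{equation}\label{local}
|g_o-g|\leq C\theta\ \text{ on }B_\rho(o,4),\qquad\Gamma g_o\leq1+C\theta\ \text{ on }V.
\end{equation}

The same construction applied to $\rho(o,\cdot)$ gives a function $p_o$ with $\Gamma p_o\leq2$ and $|p_o-\rho(o,\cdot)|\leq\frac14$ on $B_\rho(o,4)$. Let $\chi_o=(2-p_o)_+$ on this ball and $\chi_o=0$ elsewhere. Then $\chi_o\geq\frac34$ on $B_\rho(o,1)$ and $\chi_o=0$ outside $B_\rho(o,3)$. Since $h<1$, an edge meeting the support of $\chi_o$ lies in $B_\rho(o,4)$. Hence $\Gamma\chi_o\leq2$.

Let $o$ run over a maximal $1$-separated subset of $V$, and put $\varphi_o=\chi_o/\sum_{o'}\chi_{o'}$. The denominator is at least $\frac34$. By Lemma \ref{packing}, at most $C$ of the functions $\chi_o$ are nonzero somewhere on the closed neighborhood of a given vertex. Therefore $\sum_o\sqrt{\Gamma\varphi_o}\leq C$. The function $\tilde g=\sum_o\varphi_og_o$ satisfies $|\tilde g-g|\leq C\theta$ and
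\begin{equation*}
\nabla_{xy}\tilde g=\sum_o\varphi_o(x)\nabla_{xy}g_o+\sum_o\bigl(g_o(y)-g(y)\bigr)\nabla_{xy}\varphi_o.
\end{equation*}
Minkowski's inequality and \eqref{local} give $\sqrt{\Gamma\tilde g}\leq1+C\theta$. If $g$ is bounded, replace $\tilde g$ by $P_{\theta^2}\tilde g$ and apply Lemma \ref{linear}.
\end{proof}

\begin{corollary}\label{crude}
Assume \eqref{N}. Then $V_\rho(x,10)\leq CV_\rho(x,1)$ for any $x\in V$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{smooth} to $g=\min\{\rho(x,\cdot),2\}$. The function $\frac23\tilde g_+$ satisfies the assumptions of Lemma \ref{retention} and is at least $1$ outside $B_\rho(x,2)$. Hence
\begin{equation*}
c_0V_\rho(x,20)\leq\sum_y\mu(y)P_T\mathbf 1_{B_\rho(x,2)}(y)=V_\rho(x,2).
\end{equation*}
The assertion follows by scaling.
\end{proof}

\section{A Laplacian comparison inequality}
Put $\sigma=h^{1/9}$, so that $\theta=\sigma^3$. Define
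\begin{equation*}
\phi(s)=\int_0^sS(t)dt,\qquad\Phi(u)=2u+\kappa u^2.
\end{equation*}
Then $S^2=\Phi(\phi)$ and $S'=1+\kappa\phi$. Fix $x\in V$ and let $\zeta=\phi(\rho(x,\cdot))$. In the model space, $\Gamma\zeta=\Phi(\zeta)$ and $\Delta\zeta=n(1+\kappa\zeta)$. We use \eqref{flow} with
\begin{equation}\label{choice}
\nu=\theta^2,\qquad F=\Phi-J,\qquad J(u)=\Phi(U+1)(u-U)_+^2,\qquad U=\phi(5).
\end{equation}
The convex term $J$ only serves to keep the solution bounded.

\begin{lemma}\label{visc}
Assume \eqref{N}. There is a solution of \eqref{flow}, \eqref{choice} on a time interval of length one such that
\begin{gather}
\Gamma u\leq C,\qquad\Delta u\leq n(1+\kappa u)+C\sigma,\qquad u\geq0\quad\text{on }V,\label{v1}\\
|u-\zeta|\leq C\sigma\ \text{ on }B_\rho(x,4),\qquad u\geq\phi(4)-C\sigma\ \text{ elsewhere}.\label{v2}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1: the initial value.} Apply Theorem \ref{smooth} to $g=\min\{\rho(x,\cdot),4\}$ and set $u_0=\phi(\tilde g)+A\theta$. The increments of $\tilde g$ along edges are at most $2h$. Taylor's formula therefore gives
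\begin{equation*}
\Gamma u_0\leq\Phi(\phi(\tilde g))+C\theta,\qquad|\Delta u_0|\leq C/\theta,
\end{equation*}
with $C$ independent of $A$. Also $\Phi(u_0)\geq\Phi(\phi(\tilde g))+2A\theta$. Fix $A=A(n,\Lambda)$ large. For small $h$ we then have $0\leq u_0\leq U$, and the solution starting from $u_0$ satisfies $\partial_tu\geq0$ at $t=0$.

\textbf{Step 2: bounds for $\Delta u$ and $\Gamma u$.} Consider an interval $[0,t_1]$ on which the solution exists and \eqref{markov} holds, that is, $\Gamma u\leq\theta^{-2}$. By \eqref{ident} and Lemma \ref{max}, $\partial_tu\geq0$. Since $(\partial_t-\nu\Delta)u\leq F(u)$ and $F(U+1)=0$, the same lemma gives $u\leq U+1$. Thus
\begin{equation}\label{mono}
0\leq u_0\leq u\leq U+1,\qquad\Gamma u-F(u)\leq\nu\Delta u.
\end{equation}

Let $Z=\Delta u-n(1+\kappa u)$. At a point where $Z>0$ we have $\Delta u\geq n+Z>0$, and convexity gives $\Delta J(u)\geq J'(u)\Delta u\geq0$. By the product rule,
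\begin{equation*}
\Delta F(u)\leq\Delta\Phi(u)=2(1+\kappa u)\Delta u+2\kappa\Gamma u.
\end{equation*}
Using \eqref{ident}, the $CD(n,-K)$ condition and \eqref{mono}, we obtain at such a point
\begin{align*}
(\partial_t-\mathcal L)Z&\leq-\frac2n(\Delta u)^2+2(n-1)\kappa\Gamma u+\Delta F(u)-n\kappa\bigl(\Gamma u+F(u)\bigr)\\
&\leq-\frac2nZ\Delta u+n\kappa\bigl(\Gamma u-F(u)\bigr)\leq-\frac2n\left(Z-\frac{n^2\kappa\nu}2\right)\Delta u.
\end{align*}
Let $\beta>0$ solve $\beta'=-\frac2n\beta(n+\beta)$ with $\beta(0)=C/\theta\geq\sup Z_0$. Wherever $Z-n^2\kappa\nu/2>\beta$, the last expression is at most $\beta'$. Lemma \ref{max} gives
\begin{equation}\label{LY}
Z\leq C\nu+\beta(t),\qquad\beta(t)\leq\min\left\{\frac C\theta,\frac n{e^{2t}-1}\right\}.
\end{equation}
In particular $\nu\Delta u\leq C\theta$, and \eqref{mono} yields
\begin{equation}\label{grad}
\Gamma u\leq\Phi(u)+C\theta\leq C.
\end{equation}
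These constants do not depend on $t_1$. For small $h$, \eqref{markov} stays strict and $u$ stays bounded. Hence the solution exists, and the estimates hold, for all $t\geq0$.

\textbf{Step 3: comparison with the distance.} Define $T$ by $e^{2T}=1/\sigma$, and let $t\in[T,T+1]$. Then \eqref{v1} follows from \eqref{LY} and \eqref{grad}, and the lower bounds in \eqref{v2} follow from $u\geq u_0$.

For the upper bound, note that $\partial_tu\leq\Phi(u)+C\theta$. The bounded function $m(t)=u_t(x)+C\theta$ thus satisfies $m'\leq\Phi(m)$, or
\begin{equation*}
\frac d{dt}\log\frac m{2+\kappa m}\leq2.
\end{equation*}
Since $m(0)\leq C\theta$, we get $u_t(x)\leq C\theta e^{2t}\leq C\sigma^2$.

Let $f=\phi^{-1}(u_t+\sigma^2)$, where $\phi^{-1}$ is the nonnegative inverse, with derivative $\Phi^{-1/2}$. For $y\sim z$, we have $\nabla_{yz}f=\Phi(\xi)^{-1/2}\nabla_{yz}u_t$ for some $\xi$ within $Ch$ of $u_t(y)+\sigma^2$. By \eqref{grad},
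\begin{equation*}
\Phi(\xi)\geq\Phi(u_t(y))+2\sigma^2-Ch\geq\Gamma u_t(y).
\end{equation*}
Hence $\Gamma f\leq1$, and $f\leq f(x)+\rho(x,\cdot)\leq C\sigma+\rho(x,\cdot)$. Applying $\phi$ completes the proof of \eqref{v2}.
\end{proof}

The next theorem is the weak form of $\Delta\zeta\leq n(1+\kappa\zeta)$, with $\Gamma\zeta$ replaced by its model value.

\begin{theorem}\label{weak}
Assume \eqref{N}. Let $\chi\in C^2[0,\infty)$ be nonnegative and vanish on $[\phi(3),\infty)$. Then
\begin{equation*}
\sum_V\mu\bigl[n(1+\kappa\zeta)\chi(\zeta)+\Phi(\zeta)\chi'(\zeta)\bigr]\geq-C\sigma\|\chi\|_{C^2}V_\rho(x,1).
\end{equation*}
\end{theorem}

\begin{proof}
Let $u$ be given by Lemma \ref{visc}, and put $\mathcal E=\sigma\|\chi\|_{C^2}V_\rho(x,4)$. By \eqref{v2}, $\chi(u)$ and $\chi'(u)$ vanish outside $B_\rho(x,7/2)$. All sums below are therefore supported in the finite set $B_\rho(x,4)$, where $F(u)=\Phi(u)$. Since $\Gamma u\leq C$ and $|\nabla_{yz}u|\leq Ch$ on edges, summation by parts gives
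\begin{align*}
\sum\mu\,\chi(u)\Delta u&=-\sum\mu\,\Gamma(\chi(u),u)=-\sum\mu\,\chi'(u)\Gamma u+O(\mathcal E),\\
\nu\sum\mu\,\chi'(u)\Delta u&=-\nu\sum\mu\,\Gamma(\chi'(u),u)=O(\mathcal E).
\end{align*}
Using \eqref{flow}, then \eqref{v1} and \eqref{v2}, we obtain
\begin{align*}
\frac d{dt}\sum\mu\,\chi(u)&=\sum\mu\bigl[\chi(u)\Delta u+\Phi(u)\chi'(u)\bigr]+O(\mathcal E)\\
&\leq\sum\mu\bigl[n(1+\kappa\zeta)\chi(\zeta)+\Phi(\zeta)\chi'(\zeta)\bigr]+C\mathcal E.
\end{align*}
By \eqref{v2}, the integral of the left side over the time interval is $O(\mathcal E)$. Corollary \ref{crude} completes the proof.
\end{proof}

\section{Volume comparison}

\begin{theorem}\label{window}
Let $G$ satisfy the $CD(n,-K)$ condition with $n\geq2$ and $K\geq0$, and let $\Lambda\geq0$. There is $C=C(n,\Lambda)$ such that, if $Ch\leq r\leq R$ and $KR^2\leq\Lambda$, then for any $x\in V$,
\begin{equation*}
\frac{V_\rho(x,R)}{v(R)}\leq\left(1+C\left(\frac hr\right)^{1/18}\right)\frac{V_\rho(x,r)}{v(r)}.
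\end{equation*}
\end{theorem}

\begin{proof}
The errors at the radii $2^jr$ form a geometric series, so it suffices to treat $R\leq2r$. After scaling, $r=1$ and \eqref{N} holds. Let $\tau=\sqrt\sigma=h^{1/18}$. Choose smooth nonincreasing functions $a_1,a_2$ on $[0,\infty)$ with $|a_i'|\leq2/\tau$, such that $a_1$ passes from $1$ to $0$ on $[1-\tau,1]$ and $a_2$ passes from $1$ to $0$ on $[R,R+\tau]$. Put $m_i=\int_0^\infty a_iS^{n-1}$ and define $\chi$ by
\begin{equation*}
\chi(\phi(s))=S(s)^{-n}\int_0^s\left(\frac{a_1}{m_1}-\frac{a_2}{m_2}\right)S^{n-1}.
\end{equation*}
The integrand is first nonnegative and then nonpositive, and its total integral is zero. Thus $\chi\geq0$ and $\chi=0$ on $[\phi(3),\infty)$. For $u=\phi(s)$ with $s\leq1-\tau$, the value $\chi(u)$ is $m_1^{-1}-m_2^{-1}$ times
\begin{equation*}
\frac{v(s)}{S(s)^n}=\int_0^1\frac{t^{n-1}dt}{\sqrt{1+\kappa t^2\Phi(u)}}.
\end{equation*}
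Hence $\chi$ is smooth up to $0$, and $\|\chi\|_{C^2}\leq C/\tau$. Differentiating $S^n\chi(\phi)$ gives
\begin{equation*}
n(1+\kappa\phi)\chi(\phi)+\Phi(\phi)\chi'(\phi)=\frac{a_1}{m_1}-\frac{a_2}{m_2}.
\end{equation*}
Theorem \ref{weak} now yields
\begin{equation*}
\frac{V_\rho(x,1)}{m_1}-\frac{V_\rho(x,R)}{m_2}\geq-C\tau V_\rho(x,1).
\end{equation*}
Since $m_1\geq v(1)-C\tau$ and $m_2\leq v(R)+C\tau$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The case $K=0$ is contained in Theorem \ref{window}. Let $K>0$ and scale so that $\kappa=1$. Then $K=n-1\geq1$ and $h\leq\delta\min\{r,1\}$.

Let $\bar\rho(x,y)$ be the infimum of $\sum_i\rho(z_{i-1},z_i)$ over all finite sequences of vertices from $x$ to $y$ with $\rho(z_{i-1},z_i)\leq8$. Theorem \ref{smooth} applies to $\bar\rho(x,\cdot)$, and together with \eqref{lip} it gives
\begin{equation}\label{chain}
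\rho\leq\bar\rho\leq(1+C(n)\theta)\rho+1.
\end{equation}
Let $\bar B(s)=\{\bar\rho(x,\cdot)<s\}$ and $\bar V(s)=\mu(\bar B(s))$. We claim that there is $C_1=C_1(n)$ such that, for any $L>0$ and $h$ small in terms of $n$ and $L$,
\begin{equation}\label{step}
\bar V(s+L)\leq C_1e^{(n-1)L}\bar V(s),\qquad s\geq2.
\end{equation}

Let $Y$ be a maximal subset of $\bar B(s-1)$ which is $2$-separated for $\rho$. The balls $B_\rho(z,1)$, $z\in Y$, are disjoint and contained in $\bar B(s)$. Given $y\in\bar B(s+L)$, take a sequence from $x$ to $y$ of length less than $s+L$. Its last vertex reached with length less than $s-1$ is within $\rho$-distance $L+9$ of $y$. Hence the balls $B_\rho(z,L+11)$, $z\in Y$, cover $\bar B(s+L)$. For small $h$, Theorem \ref{window} gives
\begin{equation*}
V_\rho(z,L+11)\leq2\frac{v(L+11)}{v(1)}V_\rho(z,1)\leq C_1e^{(n-1)L}V_\rho(z,1).
\end{equation*}
Summing over $Y$ proves \eqref{step}.

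Fix $L$ with $C_1\leq e^{\varepsilon L/4}$. Iterating \eqref{step} and using \eqref{chain}, we find for small $\delta$ and $2\leq r\leq R$ that
\begin{equation*}
V_\rho(x,R)\leq\bar V\bigl((1+C(n)\theta)R+1\bigr)\leq Ae^{\varepsilon R/2}e^{(n-1)(R-r)}V_\rho(x,r),
\end{equation*}
where $A=A(n,\varepsilon)$. Since $v'\geq(n-1)v$, we have $e^{(n-1)(R-r)}\leq v(R)/v(r)$. If $r<2\leq R$, we first use Theorem \ref{window} between the radii $r$ and $2$. In either case,
\begin{equation*}
\frac{V_\rho(x,R)}{V_\rho(x,r)}\leq2Ae^{\varepsilon R/2}\frac{v(R)}{v(r)}.
\end{equation*}
Choose $R_1\geq2$ with $2A\leq e^{\varepsilon R_1/2}$. Then \eqref{BG} holds for $R\geq R_1$. For $R\leq R_1$ it follows from Theorem \ref{window} with $\Lambda=(n-1)R_1^2$, after decreasing $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
Put $\gamma=D_\mu/q_0$ and scale so that $q_0=2$. Then $h\leq1$ and $\rho\leq d\leq\sqrt\gamma\rho$. The neighbors of a vertex $z$ have total measure at most $\sum_yw_{zy}/q_0\leq\gamma\mu(z)$. Therefore
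\begin{equation}\label{trivial}
V(x,R)\leq(1+\gamma)^{R+1}V(x,r),\qquad0<r\leq R.
\end{equation}
Let $\delta=\delta(n,1)$ and $r_1=\sqrt\gamma/\delta$. If $K>\delta^2$ or $R\leq r_1$, then \eqref{trivial} suffices. If $K\leq\delta^2$ and $r\geq r_1$, Theorem \ref{main} gives
\begin{equation*}
\frac{V(x,R)}{V(x,r)}\leq\frac{V_\rho(x,R)}{V_\rho(x,r/\sqrt\gamma)}\leq2\gamma^{n/2}\left(\frac Rr\right)^ne^{(1+\sqrt{n-1})\sqrt KR},
\end{equation*}
because $s^n/n\leq v(s)\leq e^{\sqrt{(n-1)K}s}s^n/n$. If $r<r_1<R$, combine this estimate at the radius $r_1$ with \eqref{trivial} between $r$ and $r_1$.
\end{proof}

We next show that Theorem \ref{main} is sharp. The examples are birth and death chains whose rates are of the type associated with the Meixner and Hahn polynomials. For the curvature of general birth and death chains, see \cite{HM}.

\begin{proposition}\label{model}
Let $n\geq2$, $K\geq0$ and $\alpha=n/2$. For an integer $M\geq2$, put $Q(t)=Mt+\kappa t^2$ and $N=M^2$. Let $G_M$ be the path on $\{0,\dots,N\}$ with
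\begin{equation*}
\mu(j)=\prod_{i=1}^j\frac{Q(i+\alpha-1)}{Q(i)},\qquad w_{j,j+1}=\mu(j)Q(j+\alpha).
\end{equation*}
Then $G_M$ satisfies $CD(n,-K)$, and $h\leq\sqrt{2/M}$.
\end{proposition}

\begin{proof}
The rates are $q_{j,j+1}=Q(j+\alpha)$ and $q_{j,j-1}=Q(j)$. On every edge they are at least $M$, which gives the bound on $h$. On any graph, if $f(x)=0$, then
\begin{equation*}
4\Gamma_2f(x)=\sum_{y\sim x}\sum_{z\sim y}q_{xy}q_{yz}\bigl(f(z)-2f(y)\bigr)^2-\sum_{y\sim x}q_{xy}(D_x+D_y)f(y)^2+2(\Delta f(x))^2.
\end{equation*}
Keep only the terms with $z=x$ in the double sum, and put $\eta=2-4/n\geq0$. This gives
\begin{equation}\label{form}
4\Bigl(\Gamma_2f+K\Gamma f-\frac1n(\Delta f)^2\Bigr)(x)\geq\sum_{y\sim x}q_{xy}A_yf(y)^2+\eta(\Delta f(x))^2,
\end{equation}
where $A_y=4q_{yx}-D_x-D_y+2K$.

Let $x=j\leq N-2$, $a=Q(j+\alpha)$ and $b=Q(j)$. Expanding the quadratic $Q$ at $j$ and using $K=(2\alpha-1)\kappa$, we find
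\begin{align*}
A_{j+1}&=3Q(j+1)-Q(j+1+\alpha)-a-b+2K=-\eta(a-b),\\
A_{j-1}&=3Q(j-1+\alpha)-Q(j-1)-a-b+2K=\eta(a-b).
\end{align*}
The right side of \eqref{form} is then $\eta ab\,(f(j+1)+f(j-1))^2$, which is read as zero when $j=0$. For $j=N-1$, the coefficient $A_{j+1}$ is only larger. For $j=N$, we have $A_{N-1}=3Q(N-1+\alpha)-Q(N-1)-Q(N)+2K\geq0$.
\end{proof}

\begin{example}[Sharpness of the comparison]\label{sharp}
For fixed $0<r\leq R$, the graphs $G_M$ satisfy
\begin{equation}\label{limit}
\lim_{M\to\infty}\frac{V_\rho(0,R)}{V_\rho(0,r)}=\frac{v(R)}{v(r)}.
\end{equation}
To see this, put $s(j)=\int_0^jQ^{-1/2}=\phi^{-1}(2j/M)$. If $\Gamma f\leq1$, then $|f(i+1)-f(i-1)|\leq2Q(i)^{-1/2}$ for $0<i<N$. Summing over $0<i<j$ gives $\rho(0,j)\leq s(j)+h$. Conversely, $f(j)=\sum_{i=1}^jQ(i+\alpha)^{-1/2}$ satisfies $\Gamma f\leq1$ and $f(j)\geq s(j)-s(1+\alpha)$. Hence, uniformly in $j$,
\begin{equation*}
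\rho(0,j)=\phi^{-1}(2j/M)+O(M^{-1/2}).
\end{equation*}
Since $|(\log Q)''(t)|\leq2/t^2$, we have, uniformly in $M$,
\begin{equation*}
\log\frac{Q(i+\alpha-1)}{Q(i)}=(\alpha-1)\log\frac{Q(i+1)}{Q(i)}+O(i^{-2}).
\end{equation*}
Thus $\mu(j)=c_M\,e^{O(1/(j+1))}Q(j+1)^{\alpha-1}$ for some $c_M>0$. Finally, $Q(j)=\frac{M^2}4\Phi(2j/M)$. Up to a factor independent of $r$, the volume $V_\rho(0,r)$ is therefore asymptotic to
\begin{equation*}
\int_0^{\phi(r)}\Phi(u)^{\alpha-1}du=v(r).
\end{equation*}
This proves \eqref{limit}. The ratio $D_\mu/q_0$ is unbounded along this family, so the example makes no claim about the best exponent in Theorem \ref{graph}.
\end{example}

\begin{remark}\label{necessary}
The finiteness of $n$ cannot be dropped from either theorem. On $\mathbb Z$ with $\mu(j)=w_{j,j+1}=2^j$, the rates are $1$ and $\frac12$. They are translation invariant, so $\Gamma_2$ is a positive combination of squares of second differences and $CD(\infty,0)$ holds. The volume grows exponentially.

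A lower bound on $r/h$ is also needed in Theorem \ref{main}. On the complete graph with $m$ vertices, unit weights and counting measure, we have $4\Gamma_2f=6m\Gamma f-2(\Delta f)^2\geq(\Delta f)^2$. So $CD(4,0)$ holds, while $V_\rho(x,2h)=mV_\rho(x,h)$.
\end{remark}

We end with the bottom of the spectrum $\lambda_0(G)$ of $-\Delta$ on $\ell^2(V,\mu)$. Zhang \cite{Zhang} showed that it vanishes under $CD\psi(n,0)$ and the assumptions recalled above. The argument of Brooks \cite{Brooks} turns Theorem \ref{main} into an analogue of Cheng's bound \cite{Cheng}.

\begin{corollary}
For $n\geq2$ and $\varepsilon>0$ there is $\delta>0$ such that every graph satisfying $CD(n,-K)$ with $K\geq0$, $h<\infty$ and $h\sqrt K\leq\delta$ has
\begin{equation*}
\lambda_0(G)\leq(1+\varepsilon)\frac{(n-1)K}4.
\end{equation*}
\end{corollary}

\begin{proof}
Since $CD(n,0)$ implies $CD(n,-K)$ for every $K>0$, we may assume $K>0$ and scale so that $\kappa=1$. Fix $a>(n-1)/2$ with $a^2<(1+\varepsilon)(n-1)^2/4$. Let $\tilde g$ be given by Theorem \ref{smooth} for $g=\rho(x,\cdot)$, and put $f=e^{-a\tilde g}$. For small $\delta$, Theorem \ref{main} shows that the exponential growth rate of $V_\rho(x,\cdot)$ is less than $2a$, so $f\in\ell^2(V,\mu)$. Moreover, $\Gamma f\leq(1+C\theta)a^2e^{4ah}f^2$. Therefore
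\begin{equation*}
\lambda_0(G)\leq\frac{\sum\mu\,\Gamma f}{\sum\mu f^2}\leq(1+C\theta)a^2e^{4ah},
\end{equation*}
which gives the result when $\delta$ is small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BE}
Bakry, D., \'Emery, M.
\textit{Diffusions hypercontractives.}
S\'eminaire de probabilit\'es XIX, Lecture Notes in Math. {\bf 1123} (1985), 177-206.

\bibitem{BL}
Bakry, D., Ledoux, M.
\textit{A logarithmic Sobolev form of the Li-Yau parabolic inequality.}
Rev. Mat. Iberoam. {\bf 22} (2006), 683-702.

\bibitem{Bauer}
Bauer, F., Horn, P., Lin, Y., Lippner, G., Mangoubi, D., Yau, S.-T.
\textit{Li-Yau inequality on graphs.}
J. Differ. Geom. {\bf 99} (2015), 359-405.

\bibitem{BPS}
Blachar, G., Pajot, H., Salez, J.
\textit{Edge-regular graphs with non-negative curvature have polynomial growth.}
arXiv:2606.11094.

\bibitem{Brooks}
Brooks, R.
\textit{A relation between growth and the spectrum of the Laplacian.}
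Math. Z. {\bf 178} (1981), 501-508.

\bibitem{Cheng}
Cheng, S.-Y.
\textit{Eigenvalue comparison theorems and its geometric applications.}
Math. Z. {\bf 143} (1975), 289-297.

\bibitem{Davies}
Davies, E. B.
\textit{Analysis on graphs and noncommutative geometry.}
J. Funct. Anal. {\bf 111} (1993), 398-430.

\bibitem{DLZ}
Ding, Y., Liu, S., Zhou, C.
\textit{Wang's log-Harnack inequality for Markov chains and its applications.}
arXiv:2611.02010.

\bibitem{GHH}
Guo, Q., Huang, X., Huang, Y. C.
\textit{Nonnegative Bakry-\'Emery curvature on bounded-degree graphs implies volume doubling and Poincar\'e inequalities.}
arXiv:2607.15522.

\bibitem{Hamilton}
Hamilton, R. S.
\textit{A matrix Harnack estimate for the heat equation.}
Comm. Anal. Geom. {\bf 1} (1993), 113-126.

\bibitem{Horn}
Horn, P., Lin, Y., Liu, S., Yau, S.-T.
\textit{Volume doubling, Poincar\'e inequality and Gaussian heat kernel estimate for non-negatively curved graphs.}
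J. Reine Angew. Math. {\bf 757} (2019), 89-130.

\bibitem{HM}
Hua, B., M\"unch, F.
\textit{Ricci curvature on birth-death processes.}
arXiv:1712.01494.

\bibitem{LMP}
Liu, S., M\"unch, F., Peyerimhoff, N.
\textit{Bakry-\'Emery curvature and diameter bounds on graphs.}
Calc. Var. Partial Differential Equations {\bf 57} (2018), Paper No. 67.

\bibitem{MunchRem}
M\"unch, F.
\textit{Remarks on curvature dimension conditions on graphs.}
Calc. Var. Partial Differential Equations {\bf 56} (2017), Paper No. 11.

\bibitem{MunchPsi}
M\"unch, F.
\textit{Li-Yau inequality on finite graphs via non-linear curvature dimension conditions.}
J. Math. Pures Appl. (9) {\bf 120} (2018), 130-164.

\bibitem{MunchCD}
M\"unch, F.
\textit{Li-Yau inequality under $CD(0,n)$ on graphs.}
arXiv:1909.10242.

\bibitem{PR}
Pajot, H., Russ, E.
\textit{Infinite graphs satisfying the Bakry-\'Emery curvature condition $CD(0,n)$: The modified heat equation and applications to geometric analysis.}
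arXiv:2507.19235.

\bibitem{Zhang}
Zhang, Q.-W.
\textit{Gradient estimates and volume doubling for locally finite weighted graphs with $CD\psi(n,-K)$ condition.}
arXiv:2608.30409.

\end{thebibliography}
\end{document}
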